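\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cKM}{\mathcal{KM}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\PGL}{PGL}

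\begin{document}
\title{A short proof of wall crossing for K-moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We reprove the wall crossing theorem of Ascher, DeVleming and Liu for K-moduli spaces of $\bQ$-Gorenstein smoothable log Fano pairs, including the local VGIT presentations and the relative ampleness of the CM line bundles. The proof uses neither K\"ahler--Einstein metrics nor finite generation for valuations of higher rank. Their place is taken by an estimate for a single Jacobian, which shows that K-unstable pairs are destabilized by degenerations with bounded singularities. The same estimate gives a short proof of the optimal destabilization theorem, and hence of properness.
\end{abstract}

\maketitle

\section{Introduction}

K-stability compactifies the moduli of pairs $(X,D)$, with $X$ Fano and $D\sim_\bQ-rK_X$, once a coefficient $c$ has been chosen for $D$. The compactification depends on this choice. For example, if $Q\subset\bP^2$ is a smooth conic, then $(\bP^2,cQ)$ is K-semistable exactly for $c\le\frac34$, and for larger $c$ it is destabilized by a degeneration to $\bP(1,1,4)$ \cite{LS14}. As a result, the double conic leaves the K-moduli of plane quartics at $c=\frac38$. Ascher, DeVleming and Liu showed that such changes occur only at finitely many rational values of $c$, and that each is locally a variation of GIT quotients (VGIT).

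Fix the Hilbert polynomial $\chi_0$ of an anti-canonically polarized Fano manifold of dimension $n$, fix $r\in\bQ_{>0}$, and put $c_{\max}=\min\{1,r^{-1}\}$. For rational $c\in(0,c_{\max})$, let $\cKM_c$ be the reduced stack of K-semistable $\bQ$-Gorenstein smoothable pairs $(X,cD)$ with these invariants, and let $KM_c$ be its good moduli space (see Section \ref{sec:found}). The purpose of this article is to give a simpler proof of the following result.

\begin{thm}[{\cite[Theorem 1.2]{ADL24}}; see Theorems \ref{thm:walls} and \ref{thm:vgit}]\label{thm:main}
There are rational numbers $0=c_0<c_1<\dots<c_k=c_{\max}$ such that the K-(poly/semi)stability of $(X,cD)$ is independent of $c\in(c_i,c_{i+1})$. For $1\le i\le k-1$ and $0<\epsilon\ll1$ there are open immersions
\[
\cKM_{c_i-\epsilon}\hookrightarrow\cKM_{c_i}\hookleftarrow\cKM_{c_i+\epsilon},
\]
and the induced morphisms
\[
KM_{c_i-\epsilon}\xrightarrow{\ \phi_i^-\ }KM_{c_i}\xleftarrow{\ \phi_i^+\ }KM_{c_i+\epsilon}
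\]
are projective. These wall crossings have local VGIT presentations in the sense of \cite{AFS17}, and the CM $\bQ$-line bundle on $KM_{c_i\pm\epsilon}$ is $\phi_i^\pm$-ample.
\end{thm}

The difficulty is that the special degenerations of even one Fano variety need not be bounded: $\bP^2$ degenerates to $\bP(a^2,b^2,e^2)$ for every Markov triple $(a,b,e)$. One has to show that a bounded set of degenerations detects instability. In \cite{ADL24} this is done by a continuity method for conical K\"ahler--Einstein metrics and their Gromov--Hausdorff limits, following \cite{LWX19,TW20}. Zhou \cite{Zho23} later gave an algebraic proof, without smoothability and without the local VGIT statement, and Liu and Zhou \cite{LZ24} treated non-proportional boundaries. The algebraic approach builds on optimal destabilization \cite{BLZ22,LXZ22}, and hence on the finite generation theorem for valuations of higher rank (\cite{LXZ22}, with later proofs in \cite{XZ25,Che25}).

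We prove the required boundedness directly, using only divisorial valuations.

\begin{thm}[see Theorem \ref{thm:bdd}]\label{thm:introbdd}
Let $(X,\Delta)$ be a K-unstable log Fano pair. For $p\gg0$, a divisor computing the Fujita--Odaka invariant $\delta_p(X,\Delta)$ induces a destabilizing special test configuration with $\eta$-lc central fiber. The constant $\eta>0$ is independent of $p$, and is uniform when the degrees of $(X,\Delta)$ are bounded and $\delta(X,\Delta)$ is bounded away from zero.
\end{thm}

Here is the idea. Such a divisor $E$ is monomial in rational functions $y_1,\dots,y_n$ of bounded degree, whose limits form a transcendence basis on the central fiber $X_0$. Let $F$ be a divisor over $X_0$, with log discrepancy $A$. After inverting some of the $y_i$, the limit of $dy_1\wedge\dots\wedge dy_n$ is regular along $F$. This gives $A\ge1-\ord_F(J_0)$, where $J_0$ is the limit of a divisor $J$ of bounded degree containing $\Delta$ and the zeros of the form. On the other hand, $E$ is an lc place of a complement containing $\gamma J$, for a fixed $\gamma>0$. This gives $A\ge\gamma\ord_F(J_0)$. Hence $A\ge\gamma/(1+\gamma)$.

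Given Theorem \ref{thm:introbdd}, the walls are read off from the weights of a torus on one Hilbert scheme, and the remaining assertions of Theorem \ref{thm:main} reduce to GIT for affine schemes. Properness is not needed for this, but it comes out of the same argument.

\begin{thm}[{\cite{LXZ22}}; see Theorem \ref{thm:opt}]
The stability threshold of a K-unstable log Fano pair is computed by a divisor. Consequently each $KM_c$ is proper.
\end{thm}

\begin{rem}[Inputs and earlier ideas]
We use the general results recalled in Section \ref{sec:prelim}, the deepest being Birkar's theorems. We also use the existence of $\cKM_c$ and $KM_c$ for one fixed $c$ (Theorem \ref{thm:fixed}), which is needed to state Theorem \ref{thm:main}. None of these relies on analysis, on higher rank finite generation, or on \cite{ADL24}.

Approximation of $\delta$ by lc places of bounded complements is due to \cite{BLX22}; see also \cite{BLZ22}, and \cite{ZZ21}, where the boundedness of the resulting degenerations is raised as a question. Bases compatible with two filtrations come from \cite{AZ22}. They are used in \cite{LXZ22} to put a prescribed divisor into a complement, and that paper also proceeds by bounding degenerations. Deducing boundedness from birational boundedness and a bound on log canonical thresholds is an idea found in \cite{HMX14,Bir19,Jia20}. Lemma \ref{lem:mumford} is essentially Mumford's, and it plays a similar role in \cite{LWX19,ADL24,BHLX21}. Our use of ACC near $c=r^{-1}$ follows \cite{ADL24,Zho23}. To our knowledge, the Jacobian estimate (Proposition \ref{prop:jac}) and the resulting proof of Theorem \ref{thm:introbdd} are new.
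\end{rem}

\subsection*{Organization}
Section \ref{sec:prelim} states the results that we quote and two lemmas from GIT. Section \ref{sec:bdd} proves Theorem \ref{thm:introbdd}, and Section \ref{sec:wall} deduces Theorem \ref{thm:main}. Section \ref{sec:proper}, on which nothing else depends, treats properness.

\section{Preliminaries}\label{sec:prelim}

We work over $\bC$ and follow \cite{KM98,Kol13}. A \emph{log Fano pair} is a projective klt pair $(X,\Delta)$, with $\Delta$ an effective $\bQ$-divisor and $-K_X-\Delta$ ample. In this section $(X,\Delta)$ is such a pair, of dimension $n$.

\subsection{K-stability of log Fano pairs}
For a prime divisor $E$ over $X$, let $A(E)=A_{X,\Delta}(E)$ be its log discrepancy, and set
\[
S(E)=S_{X,\Delta}(E)=\frac1{(-K_X-\Delta)^n}\int_0^\infty\vol(-K_X-\Delta-xE)\,dx,\qquad
\delta(X,\Delta)=\inf_E\frac{A(E)}{S(E)}.
\]
We extend $A$ and $S$ homogeneously to the valuations $a\cdot\ord_E$, $a\ge0$.

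Let $\cX\to\bA^1_t$ be a normal test configuration, polarized on $X$ by a multiple of $-K_X-\Delta$. For a $\bQ$-divisor $P$ on $X$, let $P_\cX$ be the closure of $P\times\bG_m$. Suppose that the central fiber $X_0$ is integral. As $X_0=\dv(t)$, all $\bQ$-linear equivalences extend from $X$ to $\cX$. In particular $K_\cX+\Delta_\cX$ is $\bQ$-Cartier, and so is $P_\cX$ when $P$ is proportional to $K_X+\Delta$. The restriction $v$ of $\ord_{X_0}$ to $\bC(X)$ is divisorial or trivial, and by \cite[\S4]{BHJ17}
\begin{equation}\label{eq:gauss}
\ord_{X_0}\Big(\sum_i f_it^i\Big)=\min_i\,(v(f_i)+i)\qquad\text{for }f_i\in\bC(X).
\end{equation}
We call $\cX$ \emph{special} if moreover $(\cX,\Delta_\cX+X_0)$ is plt.

\begin{thm}\label{thm:K}\leavevmode
\begin{enumerate}
\item \textup{(\cite{Fuj19,Li17})} The pair $(X,\Delta)$ is K-semistable if and only if $\delta(X,\Delta)\ge1$. A normal test configuration with integral central fiber has generalized Futaki invariant $A(v)-S(v)$.
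\item \textup{(\cite{LX14}, \cite[Lemma 3.1]{LWX21})} If $(X,\Delta)$ is K-semistable, then a normal test configuration with vanishing Futaki invariant is special and has K-semistable central fiber.
\end{enumerate}
\end{thm}

Let $L\sim_\bQ-\ell(K_X+\Delta)$ be very ample and put $h_p=h^0(X,pL)$. A \emph{$p$-basis type divisor} is
\[
B=\frac1{\ell p\,h_p}\sum_{i=1}^{h_p}\dv(s_i)\sim_\bQ-K_X-\Delta,
\]
where $(s_i)$ is a basis of $H^0(X,pL)$ \cite{FO18}. Put $\delta_p=\min_B\lct(X,\Delta;B)$ and $S_p(E)=\max_B\ord_E(B)$. The minimum exists because the lct takes finitely many values on a linear system. The maximum is attained by every basis compatible with the filtration defined by $\ord_E$. Here a basis is \emph{compatible} with a filtration if each step is spanned by a subset of the basis.

\begin{thm}[\cite{BJ20}]\label{thm:BJ}
We have $\delta_p\to\delta(X,\Delta)$. For each $\tau>0$ and all $p\gg0$, the inequality $S_p(E)\le(1+\tau)S(E)$ holds for all $E$. Also, $\ord_E(B)\le(n+1)S(E)$ for every effective $B\sim_\bQ-K_X-\Delta$.
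\end{thm}

\subsection{Boundedness and complements}

\begin{thm}\label{thm:birkar}
Fix $n$ and $\eta>0$.
\begin{enumerate}
\item \textup{(\cite{Bir21})} The $\eta$-lc log Fano pairs $(X,\Delta)$ of dimension $n$ with coefficients in a fixed finite set are bounded. In particular, one integer $m$ makes all the divisors $-m(K_X+\Delta)$ very ample.
\item \textup{(\cite{Jia20})} The same holds for $\bQ$-Fano varieties $X$ of dimension $n$ with $(-K_X)^n\ge\eta$ and $\delta(X)\ge\eta$.
\item \textup{(\cite{HMX14})} The numbers $\lct(X;D)$, for $X$ klt of dimension $n$ and $D$ an effective $\bQ$-Cartier Weil divisor, satisfy the ascending chain condition.
\end{enumerate}
\end{thm}

A \emph{complement} of $(X,\Delta)$ is a $\bQ$-divisor $\Gamma\ge\Delta$ with $(X,\Gamma)$ lc and $K_X+\Gamma\sim_\bQ0$. A divisor $E$ is an \emph{lc place} of $\Gamma$ if $A_{X,\Gamma}(E)=0$.

\begin{lem}[\cite{Bir19,BLX22}]\label{lem:comp}
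Let $E$ be an lc place of some complement of $(X,\Delta)$.
\begin{enumerate}
\item There is $\Gamma'\ge0$ such that $(X,\Gamma')$ is lc, $A_{X,\Gamma'}(E)=0$ and $N(K_X+\Gamma')\sim0$, where $N$ depends only on $n$.
\item There is a normal test configuration $\cX$ with integral central fiber and $v=\ord_E$.
\item For every complement $\Gamma$ having $E$ as an lc place, $(\cX,\Gamma_\cX+X_0)$ is lc.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Lemma 3.2]{BLX22}, $E$ lies on a model $Y\to X$ of Fano type, which we may take $\bQ$-factorial, such that $(Y,E)$ has a complement. By Birkar's theorem \cite[Theorem 1.7]{Bir19}, in the form \cite[Theorem 2.8]{BLX22}, it has one of index $N=N(n)$. Pushing forward gives (1). Part (2) is contained in \cite[Theorem A.2]{BLX22}. For (3), by \eqref{eq:gauss} the log discrepancy of $X_0$ for the lc pair $(X\times\bA^1,\Gamma\times\bA^1+X\times\{0\})$ is $A_{X,\Gamma}(E)=0$. Since $K_X+\Gamma\sim_\bQ0$, this pair is crepant birational to $(\cX,\Gamma_\cX+X_0)$.
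\end{proof}

\subsection{GIT and CM line bundles}\label{sec:git}
Let a reductive group $G$ act on a scheme. For a point $z$ and a one-parameter subgroup (1-PS) $\lambda$, we write $z_\lambda=\lim_{t\to0}\lambda(t)z$. If this limit exists and $M$ is a linearized $\bQ$-line bundle, then $\mu^M(z,\lambda)$ is the Hilbert--Mumford weight, with the sign convention of \cite{MFK94}.

Our main example is a product of Hilbert schemes parametrizing an embedded variety together with some divisors on it, with $G$ the projective linear group. It carries a linearized CM $\bQ$-line bundle, which is an affine function of the coefficients given to the divisors. We normalize this bundle so that its weight at $(z,\lambda)$ is the Futaki invariant of the test configuration induced by $\lambda$ \cite{PT06}.

\begin{lem}\label{lem:mumford}
Let $G$ act linearly on a projective scheme $H$, let $M_0,M_1$ be linearized $\bQ$-line bundles, and put $f_{z,\lambda}(c)=\mu^{M_0}(z,\lambda)+c\,\mu^{M_1}(z,\lambda)$. There is a finite set $\cA$ of affine functions with rational coefficients that has the following property. For every 1-PS $\lambda$ there are finitely many 1-PS $\rho_j$ and numbers $a_j>0$ such that, for all $z\in H$,
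\[
f_{z,\lambda}=\sum_ja_jf_{z,\rho_j},\qquad f_{z,\rho_j}\in\cA,\qquad z_\lambda\in\overline{G\cdot z_{\rho_j}}.
\]
\end{lem}

\begin{proof}
Write $M_0$ and $M_1$ as rational combinations of finitely many very ample linearized bundles $Q$. Fix a maximal torus $T$. Choose a complete rational fan in its space of cocharacters such that no difference of two weights of any $H^0(H,Q)$ changes sign on a cone. After conjugating we may assume that $\lambda$ lies in $T$. Write $\lambda=\sum a_j\rho_j$ with $a_j>0$, where the $\rho_j$ are the primitive generators of the smallest cone containing $\lambda$.

Embed $H$ by $Q$ and decompose a vector over $z$ into weight vectors $z^u$. Then $-\mu^Q(z,\lambda)=\min\{\langle u,\lambda\rangle:z^u\ne0\}$, and $z_\lambda$ is given by the terms attaining the minimum. By the choice of fan, a weight that attains the minimum for $\lambda$ attains it for every $\rho_j$. This gives the linear relation, and also $(z_{\rho_j})_\lambda=z_\lambda$. Finally, there are only finitely many weights and rays.
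\end{proof}

\begin{lem}[cf.\ \cite{MFK94,Kin94}]\label{lem:affine}
Let $G$ act on an affine scheme $Y$ of finite type with a linearized line bundle $M$. Let $Y^{\rm ss}(M)$ be the locus where some invariant section of a positive power of $M$ is nonzero. Then $y\in Y^{\rm ss}(M)$ if and only if $\mu^M(y,\lambda)\ge0$ whenever $y_\lambda$ exists in $Y$. The good quotient of $Y^{\rm ss}(M)$ is projective over $Y\git G$, and $M$ descends to an ample $\bQ$-line bundle on it.
\end{lem}

\begin{proof}
Lift $y$ to a nonzero point $\tilde y$ in the total space of $M^{-1}$, which is affine. Invariant functions separate disjoint closed invariant sets, so $y\notin Y^{\rm ss}(M)$ exactly when $\overline{G\tilde y}$ meets the zero section. By \cite[Theorem 1.4]{Kem78}, this happens exactly when some 1-PS takes $\tilde y$ to the zero section in the limit. That is the condition that $y_\lambda$ exists and $\mu^M(y,\lambda)<0$. The quotient is $\Proj\bigoplus_{j\ge0}H^0(Y,M^j)^G$.
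\end{proof}

\section{Boundedness of destabilizing degenerations}\label{sec:bdd}

In this section we prove the precise form of Theorem \ref{thm:introbdd}. Fix positive integers $n$ and $d$. Throughout, $(X,\Delta)$ is a log Fano pair of dimension $n$, with a very ample divisor $L\sim_\bQ-\ell(K_X+\Delta)$, $\ell\in\bQ_{>0}$, such that
\begin{equation}\label{eq:deg}
\ell\le d,\qquad L^n\le d,\qquad L^{n-1}\cdot\Supp\Delta\le d.
\end{equation}
Degrees are taken with respect to $L$. The denominators of the coefficients of $\Delta$ are not restricted.

\begin{thm}\label{thm:bdd}
There is $\eta=\eta(n,d)>0$ with the following property. If $\frac1d<\delta(X,\Delta)<1$, then there are divisors $E_p$ over $X$, for $p\gg0$, such that $A(E_p)/S(E_p)\to\delta(X,\Delta)$ and each $E_p$ induces a special test configuration with $\eta$-lc central fiber $(X_0,\Delta_0)$.
\end{thm}

\subsection{Coordinates of bounded degree}
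A valuation $v$ is \emph{monomial} in $y_1,\dots,y_n\in\bC(X)^\times$ if $v(\sum_I a_Iy^I)=\min\{v(y^I):a_I\ne0\}$ for every nonzero Laurent polynomial over $\bC$. This property is preserved when some $y_i$ is replaced by $y_i^{-1}$.

\begin{lem}\label{lem:coord}
There is $e=e(n,d)$ such that, for every lc place $E$ of a complement of $(X,\Delta)$, the valuation $\ord_E$ is monomial in functions $y_i=s_i/s_i'$, $1\le i\le n$, with $s_i,s_i'\in H^0(X,eL)$.
\end{lem}

\begin{proof}
Take $\Gamma'$ from Lemma \ref{lem:comp}(1) and put $V=\Supp\Gamma'$. Adjunction on a general curve section gives $-K_X\cdot L^{n-1}\le(n-1)d+2$. Hence $\deg V\le N((n-1)d+2)$, and the embedded pairs $V\subset X$ lie in a family of finite type depending only on $n$ and $d$.

Choose a resolution $Y\to X$ with a reduced snc divisor $\Sigma$ containing the exceptional locus and the preimage of $V$. Cover $Y$ by finitely many open sets $U$ with \'etale maps $(y_1,\dots,y_n)\colon U\to\bA^n$ such that $\Sigma\cap U\subset(y_1\cdots y_n=0)$. All the $y_i$ are quotients of forms of some degree $e$. If we make these choices on a geometric generic fiber of the family, they spread out over a dense open subset of a generically finite cover of that component of the base. So by noetherian induction one $e$ serves the whole family.

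Now take a chart $U$ that meets the center of $E$. The crepant pull-back of $\Gamma'$ to $Y$ is at most $\Sigma$, so
\[
0\le A_{U,\dv(y_1\cdots y_n)}(E)\le A_{X,\Gamma'}(E)=0.
\]
As $U\to\bA^n$ is \'etale, the restriction of $\ord_E$ to $\bC(y_1,\dots,y_n)$ has log discrepancy zero for $\bA^n$ with its toric boundary. Such a valuation is toric, which is the assertion.
\end{proof}

\subsection{The Jacobian estimate}
Put $q=(2ne+1)d$.

\begin{prop}\label{prop:jac}
Let $\gamma\in\bQ_{>0}$ and let $E$ be a divisor over $X$. Suppose that for every $J\in|qL|$ there is a complement $\Gamma\ge\Delta+\gamma J$ having $E$ as an lc place. Then the test configuration $\cX$ induced by $E$ is special, and $(X_0,\Delta_0)$ is $\frac{\gamma}{1+\gamma}$-lc.
\end{prop}

\begin{proof}
Let $\nu\colon X_0^\nu\to X_0\subset\cX$ be the normalization, and define the different $\Theta\ge0$ by $K_{X_0^\nu}+\Theta=\nu^*(K_\cX+\Delta_\cX+X_0)$. Fix a prime divisor $F$ over $X_0^\nu$. We will bound $A_{X_0^\nu,\Theta}(F)$ from below in two ways.

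\emph{Step 1: a form that is regular along $F$.}
Take $y_1,\dots,y_n$ from Lemma \ref{lem:coord}, and put $w_i=\ord_E(y_i)$ and $\tilde y_i=t^{-w_i}y_i$. Write a nonzero polynomial as $g=\sum_wg_w$, with $g_w$ homogeneous of degree $w$ for the weights $w_i$. Then $g(\tilde y)=\sum_wt^{-w}g_w(y)$, and $\ord_E(g_w(y))=w$ whenever $g_w\neq0$. By \eqref{eq:gauss}, $g(\tilde y)$ has order zero along $X_0$. So the $\tilde y_i$ restrict to algebraically independent rational functions $\bar y_i$ on $X_0$. After inverting some of the $y_i$, we may assume that $\ord_F(\bar y_i)\ge0$ for all $i$. Then
\[
\omega_0=d\bar y_1\wedge\dots\wedge d\bar y_n
\]
is nonzero, and is regular at the generic point of $F$.

\emph{Step 2: the choice of $J$.}
Let $\omega=dy_1\wedge\dots\wedge dy_n$, and write $y_i=s_i/s_i'$ with $s_i,s'_i\in H^0(X,eL)$. By the quotient rule, the Weil divisor $\dv(\omega)+2\sum_i\dv(s_i')$ on $X$ is effective. Its degree is $K_X\cdot L^{n-1}+2neL^n\le2ned$. Adding $\Supp\Delta$ gives an effective Weil divisor of degree at most $q$. A prime divisor of degree $a$ lies on a hypersurface of degree $a$ that does not contain $X$, namely a general cone over it. Hence there is $J\in|qL|$ with
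\[
J\ge P:=\dv(\omega)+\Delta.
\]

\emph{Step 3: the first bound.}
On $\cX$ consider the form
\[
\Omega=d\tilde y_1\wedge\dots\wedge d\tilde y_n\wedge\frac{dt}t=t^{-\sum w_i}\,\omega\wedge\frac{dt}t.
\]
By the first expression, $\Omega$ has a simple pole along $X_0$ with residue $\omega_0$. By the second, its divisor away from $X_0$ is $\dv(\omega)\times\bG_m$. Thus $\dv(\Omega)+\Delta_\cX+X_0=P_\cX$. This divisor is $\bQ$-Cartier, and taking residues gives $\dv(\omega_0)+\Theta=\nu^*P_\cX$ (see \cite[\S4.1]{Kol13}). The divisor $J_\cX-P_\cX$ is effective and $\bQ$-Cartier, and does not contain $X_0$. Writing $\ord_F(\omega_0)\ge0$ for the order of the form on a model containing $F$, we obtain
\begin{equation}\label{eq:first}
A_{X_0^\nu,\Theta}(F)=1+\ord_F(\omega_0)-\ord_F(\nu^*P_\cX)\ge1-\ord_F(\nu^*J_\cX).
\end{equation}

\emph{Step 4: the second bound.}
By the hypothesis and Lemma \ref{lem:comp}(3), the pair $(\cX,\Delta_\cX+\gamma J_\cX+X_0)$ is lc. By adjunction so is $(X_0^\nu,\Theta+\gamma\nu^*J_\cX)$. Therefore
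\begin{equation}\label{eq:second}
A_{X_0^\nu,\Theta}(F)\ge\gamma\ord_F(\nu^*J_\cX).
\end{equation}

Adding $\gamma$ times \eqref{eq:first} to \eqref{eq:second} gives $(1+\gamma)A_{X_0^\nu,\Theta}(F)\ge\gamma$. As $F$ was arbitrary, $(X_0^\nu,\Theta)$ is $\frac\gamma{1+\gamma}$-lc, and in particular klt. By inversion of adjunction \cite[Theorem 4.9]{Kol13}, $(\cX,\Delta_\cX+X_0)$ is plt. So $X_0$ is normal, and $\Theta=\Delta_0$ because $X_0$ is Cartier.
\end{proof}

It remains to find destabilizing divisors to which the proposition applies.

\begin{proof}[Proof of Theorem \ref{thm:bdd}]
Put $\gamma=1/(d^2q(n+1))$, and set $h_j=0$ for $j<0$. Since $h_p\sim L^np^n/n!$, we have
\[
\gamma_p:=\frac{\delta_p}{\ell p\,h_p}\sum_{i\ge1}h_{p-iq}\ \longrightarrow\ \frac{\delta(X,\Delta)}{\ell q(n+1)}>\gamma .
\]
Take $p$ so large that $\gamma_p\ge\gamma$ and $\delta_p<1$. Choose a $p$-basis type divisor with lct equal to $\delta_p$, and a divisor $E_p$ computing this lct. Then
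\begin{equation}\label{eq:Ep}
A(E_p)\le\delta_pS_p(E_p).
\end{equation}
By Theorem \ref{thm:BJ}, it follows that $A(E_p)/S(E_p)\to\delta(X,\Delta)$.

Let $J\in|qL|$. Any two filtrations of a finite-dimensional vector space have a common compatible basis. Choose one for the filtrations of $H^0(X,pL)$ by $\ord_{E_p}$ and by the subspaces $H^0(X,pL-iJ)$, which have dimensions $h_{p-iq}$. The resulting basis type divisor $B$ satisfies
\[
\ord_{E_p}(B)=S_p(E_p),\qquad\delta_pB\ge\gamma_pJ\ge\gamma J.
\]
The pair $(X,\Delta+\delta_pB)$ is lc by the definition of $\delta_p$, and $E_p$ is an lc place of it by \eqref{eq:Ep}. Adding a general effective divisor $\bQ$-linearly equivalent to $-(1-\delta_p)(K_X+\Delta)$, we get a complement $\Gamma\ge\Delta+\gamma J$ with $E_p$ as an lc place. So Proposition \ref{prop:jac} applies, and we may take $\eta=\gamma/(1+\gamma)$.
\end{proof}

\section{Wall crossing for K-moduli spaces}\label{sec:wall}

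In this section we prove Theorem \ref{thm:main}, which is the combination of the next two statements.

\begin{thm}\label{thm:walls}
There are rational numbers $0=c_0<\dots<c_k=c_{\max}$ such that, for every smoothable pair $(X,D)$, the K-(poly/semi)stability of $(X,cD)$ is independent of the rational number $c\in(c_i,c_{i+1})$. For $1\le i\le k-1$ and rational $0<\epsilon\ll1$, the stacks $\cKM_{c_i\pm\epsilon}$ are open substacks of $\cKM_{c_i}$.
\end{thm}

\begin{thm}\label{thm:vgit}
Let $b=c_i$, where $1\le i\le k-1$.
\begin{enumerate}
\item The induced morphisms $\phi^\pm\colon KM_{b\pm\epsilon}\to KM_b$ are projective. The CM $\bQ$-line bundle descends to $KM_{b\pm\epsilon}$ and is $\phi^\pm$-ample.
\item Let $z$ be a closed point of $\cKM_b$, with stabilizer $G_z$. There are an affine $G_z$-scheme $W$ with a fixed point over $z$, a character $\theta$ of $G_z$, and an affine \'etale morphism $W\git G_z\to KM_b$, along which the wall crossing pulls back to
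\[
[W^-/G_z]\hookrightarrow[W/G_z]\hookleftarrow[W^+/G_z],\qquad W^-\git G_z\to W\git G_z\leftarrow W^+\git G_z .
\]
Here $W^\pm$ are the VGIT chambers, namely the loci where some semi-invariant function of weight $\theta^{\pm j}$, $j>0$, is nonzero.
\end{enumerate}
\end{thm}

\subsection{Foundations}\label{sec:found}

\begin{defn}
A \emph{smoothable pair} $(X,D)$ consists of a $\bQ$-Fano variety and an effective Weil divisor that form the central fiber of a family $(\cX,\cD)$ over a smooth pointed curve. We require that $-K_\cX$ is $\bQ$-Cartier and relatively ample, that $\cD\sim_\bQ-rK_\cX$ over the curve, and that the other fibers are Fano manifolds with Hilbert polynomial $\chi_0$ together with smooth divisors.
\end{defn}

For real $c$ and a divisor $E$ over $X$, put
\[
\beta_c(E)=A_X(E)-c\ord_E(D)-(1-rc)S_X(E),
\]
and let $I(X,D)$ be the set of $c\in(0,c_{\max})$ such that $\beta_c(E)\ge0$ for all $E$. This is an interval, possibly empty, and it is closed in $(0,c_{\max})$. By Theorem \ref{thm:K}(1), its rational points are the $c$ for which $(X,cD)$ is K-semistable. Note that
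\begin{equation}\label{eq:jiang}
c\in I(X,D)\quad\Longrightarrow\quad\delta(X)\ge1-rc .
\end{equation}
An upper or lower endpoint of $I(X,D)$ that lies in $(0,c_{\max})$ is called an \emph{upper} or \emph{lower threshold} of $(X,D)$.

We use the same parameter spaces as \cite{ADL24}. Let $m$ be sufficiently divisible and $G=\PGL(\chi_0(m))$. Let $H$ be the reduced closure, in a product of two Hilbert schemes, of the locus of smooth pairs embedded by $|-mK_X|$. Let $Z\subset H$ be the locus of smoothable pairs embedded by $|-mK_X|$.

We recall why $Z$ is open. Normality of $X$ is an open condition. At a point where $X$ is normal, take a curve in $H$ that generically parametrizes smooth pairs. The relations $\cO(1)\sim-mK_\cX$ and $\cD\sim_\bQ-rK_\cX$ extend over its integral central fiber. So the family is $\bQ$-Gorenstein, and being klt is a further open condition. When $X$ is klt, the sheaves of $\bQ$-Cartier Weil divisors on $\cX$ are Cohen--Macaulay \cite[Corollary 5.25]{KM98}, so the limit of the divisors has no embedded points. Completeness of the linear system is then open by Kawamata--Viehweg vanishing.

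The last two facts also show that very ampleness of $-mK$ extends from a $\bQ$-Fano central fiber to a neighborhood. Hence $Z$ contains every smoothable pair with $-mK_X$ very ample. Likewise, if $z\in Z$ represents $(X,D)$, then a special test configuration of $(X,cD)$ with $-mK_{X_0}$ very ample is induced by a 1-PS $\lambda$ of $G$ with $z_\lambda\in Z$.

For rational $c\in(0,c_{\max})$, let $Z_c\subset Z$ be the locus where $(X,cD)$ is K-semistable. By \eqref{eq:jiang} and Theorem \ref{thm:birkar}(2), it contains all such smoothable pairs once $m$ is sufficiently divisible. Then $\cKM_c=[Z_c/G]$ by definition. This is the reduced closed substack of smoothable pairs in the stack of all K-semistable pairs, so the general theory gives the following.

\begin{thm}[\cite{BLX22,Xu20,BX19,ABHLX20}; see {\cite[Theorem 2.21]{XZ20}}]\label{thm:fixed}
For each rational $c\in(0,c_{\max})$, the locus $Z_c$ is open in $Z$, and $\cKM_c$ has a good moduli space $KM_c$, which is a separated algebraic space of finite type.
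\end{thm}

Write the CM $\bQ$-line bundle on $H$ as $M_0+cM_1$, and define $f_{z,\lambda}$ as in Lemma \ref{lem:mumford}. The CM $\bQ$-line bundle of $\cKM_c$ is a positive multiple of the restriction of $M_0+cM_1$. If $z$ and $z_\lambda$ lie in $Z$, and $v$ is the valuation of the induced test configuration, then
\begin{equation}\label{eq:fut}
f_{z,\lambda}(c)=\beta_c(v)\qquad\text{for all real }c.
\end{equation}
Indeed, both sides are affine in $c$, and they agree for small rational $c>0$ by Theorem \ref{thm:K}(1). Moreover $f_{z,\lambda}=f_{z_\lambda,\lambda}=-f_{z_\lambda,\lambda^{-1}}$. Applying \eqref{eq:fut} to $(z_\lambda,\lambda^{\pm1})$, we find:
\begin{equation}\label{eq:zero}
\text{if $\beta_c\ge0$ on all divisors over the pair $z_\lambda\in Z$, then } f_{z,\lambda}(c)=0.
\end{equation}

\subsection{K-semistable thresholds}

\begin{prop}\label{prop:thr}
Fix a real number $c^\sharp<r^{-1}$. The thresholds $b\le c^\sharp$ of all smoothable pairs form a finite set of rational numbers. Furthermore, let $m$ be sufficiently divisible in terms of $\chi_0,r,c^\sharp$, and let $b\le c^\sharp$ be an upper (resp.\ lower) threshold of $z\in Z$. Then there is a 1-PS $\rho$ such that
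\[
z_\rho\in Z_b\quad\text{and}\quad f_{z,\rho}(c)=a(c-b),\quad\text{with $a<0$ (resp.\ $a>0$).}
\]
\end{prop}

\begin{proof}
Let $b\le c^\sharp$ be an upper (resp.\ lower) threshold of $(X,D)$. By \eqref{eq:jiang} and Theorem \ref{thm:birkar}(2), the divisor $L=-\ell_0K_X$ is very ample for some $\ell_0=\ell_0(\chi_0,r,c^\sharp)$. Since $\beta_b\ge0$ and $\ord_E(D)\le r(n+1)S_X(E)$, we have
\[
A_{X,cD}(E)\ge\big(1-rb-r(n+1)|c-b|\big)S_X(E)\qquad\text{for all }E.
\]
Let $c>b$ (resp.\ $c<b$) be rational and close to $b$. As $S_{X,cD}=(1-rc)S_X$, the pair $(X,cD)$ is log Fano and $\frac12<\delta(X,cD)<1$. It satisfies \eqref{eq:deg}, with $\ell=\ell_0/(1-rc)$, for some $d=d(\chi_0,r,c^\sharp)\ge2$.

By Theorem \ref{thm:bdd}, $(X,cD)$ has a special test configuration with negative Futaki invariant such that $X_0$ is an $\eta(n,d)$-lc $\bQ$-Fano variety. By Theorem \ref{thm:birkar}(1), we can choose $m$, depending only on $\chi_0,r,c^\sharp$, so that $-mK_X$ and $-mK_{X_0}$ are very ample. Thus $(X,D)$ is represented by a point $z\in Z$, and there is a 1-PS $\lambda$ with $z_\lambda\in Z$ and $f_{z,\lambda}(c)<0$.

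Lemma \ref{lem:mumford} now gives a 1-PS $\rho$ with $f_{z,\rho}\in\cA$ and $f_{z,\rho}(c)<0$. We have $z_\rho\in Z$, because $Z$ is open and invariant and $z_\lambda\in\overline{Gz_\rho}$. Let $c$ tend to $b$. Since $\cA$ is finite, one such function $f=f_{z,\rho}$ is negative along a sequence converging to $b$. But $f(b)\ge0$ by \eqref{eq:fut}. So $f(c)=a(c-b)$, with $a$ of the stated sign.

In particular, $b$ is the root of a nonzero member of $\cA$. This proves finiteness and rationality. Finally, $z_\rho\in Z_b$ by Theorem \ref{thm:K}(2).
\end{proof}

\subsection{Coefficients near the log Calabi--Yau value}

\begin{lem}\label{lem:acc}
There is $c^\sharp<r^{-1}$ such that every threshold of a smoothable pair is at most $c^\sharp$.
\end{lem}

\begin{proof}
Choose $c^\sharp<r^{-1}$ so that none of the numbers in Theorem \ref{thm:birkar}(3) lies in $(c^\sharp,r^{-1})$. Suppose that $b>c^\sharp$ is a threshold. Apply Proposition \ref{prop:thr} with $b$ in place of $c^\sharp$, and let $(X_0,D_0)$ be the pair $z_\rho$. Then $(X_0,bD_0)$ is klt, so $\lct(X_0;D_0)\ge r^{-1}$. This says that $\beta_{1/r}\ge0$ on all divisors over $X_0$. By \eqref{eq:zero} we get $a(r^{-1}-b)=0$, a contradiction.
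\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:walls}]
By Proposition \ref{prop:thr} and Lemma \ref{lem:acc}, there are finitely many thresholds $c_1<\dots<c_{k-1}$ in total, and they are rational. So K-semistability is constant on each $(c_i,c_{i+1})$.

Suppose that $(X,cD)$ is K-semistable on this interval. Its normal test configurations do not depend on $c$, and neither does the property of being a product or trivial. The Futaki invariant of each one is an affine function of $c$ that is nonnegative on the open interval. It therefore vanishes there either everywhere or nowhere. Hence K-polystability and K-stability are constant as well.

Every nonempty $I(X,D)$ contains a threshold or the midpoint of some $(c_i,c_{i+1})$, so one $m$ serves for all $c$. Since each $I(X,D)$ is closed in $(0,c_{\max})$, we have $Z_{c_i\pm\epsilon}\subset Z_{c_i}$. These inclusions are open by Theorem \ref{thm:fixed}.
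\end{proof}

\subsection{Local VGIT and relative ampleness}
Fix $m$ that serves for all $c$, and for Proposition \ref{prop:thr} with $c^\sharp$ as in Lemma \ref{lem:acc}. Let $M$ be a positive multiple of $M_1$ that is a linearized line bundle.

\begin{lem}\label{lem:HM}
Let $b=c_i$ and $z\in Z_b$. Then $z\in Z_{b\pm\epsilon}$ if and only if $\pm\mu^M(z,\lambda)\ge0$ for every 1-PS $\lambda$ with $z_\lambda\in Z_b$.
\end{lem}

\begin{proof}
If $z_\lambda\in Z_b$, then $f_{z,\lambda}(b\pm\epsilon)=\pm\epsilon\,\mu^{M_1}(z,\lambda)$ by \eqref{eq:zero}. This is nonnegative when $z\in Z_{b\pm\epsilon}$. If $z\notin Z_{b+\epsilon}$ (resp.\ $z\notin Z_{b-\epsilon}$), then $b$ is an upper (resp.\ lower) threshold of $z$. The 1-PS from Proposition \ref{prop:thr} then violates the inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vgit}]
We use that good moduli spaces are universal for maps to algebraic spaces and commute with base change \cite{Alp13}. Universality gives the morphisms $\phi^\pm$.

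(1) For rational $c$, the stabilizer of a point with closed orbit in $Z_c$ is reductive. By \eqref{eq:zero}, each of its 1-PS acts trivially on the fiber of $M_0+cM_1$, and hence so does its identity component. The number of components of the stabilizers is bounded. So by \cite[Theorem 10.3]{Alp13}, $M_0+cM_1$ descends to a $\bQ$-line bundle $\Lambda_c$ on $KM_c$.

Let $\Spec R\to KM_b$ be \'etale and put $Y=Z_b\times_{KM_b}\Spec R$. Then $[Y/G]\to\Spec R$ is a good moduli space, so $Y$ is affine and $Y\git G=\Spec R$. The fibers of $Y\to\Spec R$ over closed points are identified with closed fibers of $Z_b\to KM_b$. Thus a 1-PS has a limit at $y\in Y$ exactly when it has a limit in $Z_b$ at the image of $y$. Lemmas \ref{lem:affine} and \ref{lem:HM} give
\begin{equation}\label{eq:chart}
Z_{b\pm\epsilon}\times_{KM_b}\Spec R=Y^{\rm ss}(M^{\pm1}).
\end{equation}
Therefore $KM_{b\pm\epsilon}\times_{KM_b}\Spec R$ is projective over $\Spec R$, and $\pm M_1$ descends to an ample $\bQ$-line bundle on it. Properness and relative ampleness are \'etale local on the base. So $\phi^\pm$ is proper, and $\Lambda_{b\pm\epsilon}-(\phi^\pm)^*\Lambda_b$, which is the descent of $\pm\epsilon M_1$, is $\phi^\pm$-ample. This proves (1).

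(2) Choose $R$ so that some $y\in Y$ lies over $z$. The orbit of $y$ is closed, with stabilizer $G_z$. Luna's slice theorem \cite{Lun73} gives an affine $G_z$-invariant locally closed subscheme $W\ni y$ such that $W\git G_z\to\Spec R$ is \'etale and $[W/G_z]$ is the base change of $[Y/G]$ along it.

By reductivity, $M|_W$ has a semi-invariant section that is nonzero at $y$. Some invariant function vanishes on the zero locus of this section but not at $y$. After inverting that function, $M|_W$ is the trivial bundle twisted by a character. So for a suitable $\theta$, the invariant sections of $M^j|_W$ are the semi-invariant functions of weight $\theta^j$, for all integers $j$.

Now replace $\Spec R$ by $W\git G_z$, so that $[Y/G]=[W/G_z]$. The morphism $\Spec R\to KM_b$ is affine because $KM_b$ is separated. Semistable loci are defined by sections on this stack, so \eqref{eq:chart} identifies the preimage of $\cKM_{b\pm\epsilon}$ with $[W^\pm/G_z]$. Passing to good moduli spaces finishes the proof.
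\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\begin{rem}
Our charts are \'etale and affine, as \cite{AFS17} requires, and they preserve stabilizers and closed points. It is also stated in \cite[\S3]{ADL24} that $KM_c$ is a scheme and that the charts can be taken finite over their images. These two assertions are not part of Theorem \ref{thm:main}, and we neither use nor reprove them.
\end{rem}

\section{Properness}\label{sec:proper}

We finish by deducing optimal destabilization from Theorem \ref{thm:bdd}. The result is due to Liu, Xu and Zhuang \cite{LXZ22}; another route to properness is given in \cite{BLXZ25}.

\begin{thm}\label{thm:opt}
If $(X,\Delta)$ is a log Fano pair with $\delta(X,\Delta)<1$, then $\delta(X,\Delta)=A(E)/S(E)$ for some divisor $E$ over $X$. Consequently each $KM_c$ is proper.
\end{thm}

\begin{proof}
Theorem \ref{thm:bdd} applies to $(X,\Delta)$ for large $d$. The central fibers induced by the $E_p$ are $\eta$-lc, and their coefficients lie in a fixed finite set. By Theorem \ref{thm:birkar}(1), there is one embedding of $X$, by $|-m(K_X+\Delta)|$, in which each of these test configurations is induced by a 1-PS $\lambda_p$.

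Let $H$ be the product of the Hilbert schemes containing $X$, the components of $\Delta$, and the hyperplane sections $D$ of $X$. Let $M_0+cM_1$ be the CM $\bQ$-line bundle for the boundary $\Delta+\frac cmD$. Lemma \ref{lem:mumford} attaches to $\lambda_p$ finitely many 1-PS $\rho_{p,j}$ and numbers $a_{p,j}>0$, which do not depend on $D$. The limit of $X$ under $\rho_{p,j}$ is a normal variety, since it degenerates further to the limit under $\lambda_p$. So $\rho_{p,j}$ defines a divisorial or trivial valuation $v_{p,j}$.

Choose $D$ very general, so that the countably many valuations $\ord_{E_p}$ and $v_{p,j}$ all take the value zero on $D$. By Theorem \ref{thm:K}(1), the affine function attached to each such valuation $v$ is $A(v)-(1-c)S(v)$. The lemma therefore says that the vectors $(A(v_{p,j}),S(v_{p,j}))$ lie in a finite set, and that
\[
(A(E_p),S(E_p))=\sum_ja_{p,j}\,(A(v_{p,j}),S(v_{p,j})).
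\]
So for each $p$, some nontrivial $v_{p,j}$ satisfies
\[
\delta(X,\Delta)\le\frac{A(v_{p,j})}{S(v_{p,j})}\le\frac{A(E_p)}{S(E_p)}.
\]
The middle term takes finitely many values and the right side tends to $\delta(X,\Delta)$. This proves the first assertion.

By \cite[Corollary 1.4]{BHLX21}, the first assertion implies that the K-moduli space of all log Fano pairs of given dimension, volume and coefficient $c$ is proper. The space $KM_c$ is a closed subspace of it.
\end{proof}

\end{document}
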